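\documentclass[aps,prx,reprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\scalar}[1]{\langle #1\rangle}

\begin{document}
\title{A counting rule for the bending of quasicircles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wrapping a closed wire tightly in foil produces two creased sheets, one on each side of the wire. Here, it is proven that when the wire lies at infinity, the creases and their angles determine the wire. Formally, an orientation-preserving homeomorphism between two non-round quasicircles that matches both bending laminations of their convex hulls is the restriction of an isometry, in hyperbolic as well as in anti-de Sitter space. No invariance under a group is assumed. This settles uniqueness in the universal versions of the bending conjectures of Thurston and Mess. In particular, a composition of two nontrivial left earthquakes has at most one fixed point in universal Teichm\"uller space.
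\end{abstract}
\maketitle

Cauchy~\cite{Cauchy} proved that a convex polyhedron is determined by its faces. In hyperbolic space, dihedral angles can serve instead: Andreev~\cite{Andreev} and Rivin~\cite{Rivin} showed that they determine a convex polyhedron whose vertices are at infinity. When the vertices are replaced by a Jordan curve, the convex hull is bounded by two pleated surfaces, and the edges with their angles become two measured laminations. Thurston conjectured that these bending laminations determine the curve when it is the limit set of a quasi-Fuchsian, non-Fuchsian group. Bonahon and Otal~\cite{BO} characterized the laminations that occur and proved uniqueness for rational ones. Dular and Schlenker~\cite{DS24} proved the conjecture, for all convex cocompact groups, and Dular~\cite{Dular} treated geometrically finite groups. The companion conjecture, on induced metrics, was recently proven as well~\cite{DS26}.

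Mess~\cite{Mess} raised the same question in anti-de Sitter (AdS) space. There, the curve is the graph of a circle homeomorphism, and the two laminations are those of the left and right earthquakes that extend it. For closed surface groups, Bonsante and Schlenker~\cite{BS} proved existence, and uniqueness near the Fuchsian locus. Prosanov, Schlenker and Smith~\cite{PSS} recently obtained uniqueness for these groups in general.

In all of these results the curve is periodic, and so belongs to a deformation space of finite dimension. The universal versions of the conjectures drop the group and concern arbitrary quasicircles. For these, existence results include ($i$) the realization of induced metrics by Bonsante, Danciger, Maloni and Schlenker~\cite{BDMS}; and ($ii$) the realization, in AdS space, of bounded strongly filling laminations by Merlin and Schlenker~\cite{MS}. Whether the laminations determine the quasicircle appears to have remained open in both geometries.

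Here, it is shown that they do. The method resembles Nassar's count of the isometric modes of a periodic shell~\cite{Nassar}, which joins a static-geometric analogy to a virtual work lemma so that two complementary quantities constrain each other. Below, a similar analogy turns a change of shape that preserves bending into a displacement without strain, and virtual work controls that displacement. Without periodicity there are no finite dimensions to count. Fixed points are counted instead, a device used for circle domains by He and Schramm~\cite{HS} and for overlapping disks by Mishchenko~\cite{Mish}. The analogy, the count and the lemma are presented in turn, followed by their consequences. Three technical proofs are given in the Supplemental Material.

\subsection*{The static-geometric analogy}
Consider on $\R^4$ a form $\scalar{\cdot,\cdot}$ of signature $(3,1)$ in the hyperbolic case ($\kappa=1$) and $(2,2)$ in the AdS case ($\kappa=-1$). Null lines make up, respectively, the Riemann sphere with the group $G=\PSL_2(\C)$, and the torus $\RP^1\times\RP^1$ with the group $G=\PSL_2(\R)^2$. A \emph{curve} is an oriented Jordan curve in the first case and the graph of an increasing homeomorphism in the second. A \emph{circle} is a curve cut out by a plane. The group $G$ acts simply transitively on triples of points that are in positive order on some curve.

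Both cases can be drawn in the complex plane. In the hyperbolic case, let $\hat\xi$ be a future null vector above the point $\xi$. In the AdS case, write $\RP^1=\R/\pi\Z$ and lift all curves to the cylinder $\R^2/\Z(\pi,\pi)$, identified with $\C\setminus\{0\}$ by $z=e^{x-y+i(x+y)}$. Let $\hat\xi=(\cos x,\sin x)\otimes(\cos y,\sin y)$, so that
\[
\scalar{\hat\xi,\hat\eta}=-\sin(x_\xi-x_\eta)\sin(y_\xi-y_\eta).
\]
Either way, $\scalar{\hat\xi,\hat\eta}<0$ for distinct points of a curve. Two distinct circles are disjoint, or tangent at one point, or cross at two points.

A \emph{disk} $D$ is an open side of a circle $C$, and $C$ is oriented with $D$ on its left. Its polar vector $a$ is orthogonal to $C$, satisfies $\scalar{a,a}=\kappa$, and is signed so that
\begin{equation}\label{eq:sign}
\scalar{a,\hat\xi}\geq0\ \text{ on }\overline D,\qquad \scalar{a,\hat\xi}\leq0\ \text{ off }D.
\end{equation}
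In the AdS case, \eqref{eq:sign} is valid only within a distance $\pi$ of $C$, measured along $y$. This range contains every curve that meets $C$.

Now let $\Lambda$ be a curve, with left side $\Omega_+$ and right side $\Omega_-$. Definitions are given for $\Omega_+$; those for $\Omega_-$ follow by reversing $\Lambda$ and using the chart $1/z$. A \emph{support disk} is a disk in $\Omega_+$ whose boundary meets $\Lambda$ in two or more \emph{contact points}. Support disks correspond to the support planes of one boundary component of the convex hull. The following description is classical; see~\cite{EM,BB} for the hyperbolic case and~\cite{Thurston,Mess,DiafSeppi} for the AdS case.

Fix a disk $D_0$ and regard $\partial D_0$ as $\partial\Hy^2$. There are an increasing homeomorphism $F:\partial\Hy^2\to\Lambda$ and a measured geodesic lamination $\beta_+$ on $\Hy^2$, the \emph{bending lamination}, with two properties. First, the contact set of a support disk, pulled back by $F$, spans a leaf or a closed complementary region of $\beta_+$, and these cover $\Hy^2$. In particular, contact points are dense in $\Lambda$. Second, the support disks form the metric tree dual to $\beta_+$. Along a path of that tree, parametrized by the measure $t$ crossed,
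\begin{equation}\label{eq:cocycle}
D_t=B(t)D_0,\qquad \dot B=BJ_{\ell(t)},
\end{equation}
and $B(t)\in G$ agrees with $F$ on the contact set of $D_t$. Therein, $\ell(t)$ is the leaf being crossed. The generator $J_\ell$ is the rotation about $\ell$ at unit rate or, in the AdS case, the translation along $\ell$ in the second factor at twice that rate. Equation~\eqref{eq:cocycle} is the usual definition of the bending cocycle by limits of finite products, in differential form.

A \emph{chord} is a disk with two distinct boundary points $(\xi_1,\xi_2)$; a chord of $\Lambda$ is a support disk with two contact points. The \emph{front arc} runs from $\xi_1$ to $\xi_2$ and the \emph{back arc} from $\xi_2$ to $\xi_1$. Let $e$ be the unit vector orthogonal to $a$, $\hat\xi_1$ and $\hat\xi_2$ that is positive on the front arc. A chord can move forward in two ways. In a \emph{turn}, its endpoints are fixed and
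\begin{equation}\label{eq:turn}
\dot a=e,\qquad \dot e=-\kappa a,
\end{equation}
so that the disk grows through its front arc and shrinks through its back arc. In a \emph{cut}, the disk and one endpoint $\xi$ are kept, and the other endpoint is replaced by a point $\zeta$ of the open front arc. Then
\begin{equation}\label{eq:cut}
e\mapsto e+k\hat\xi,\qquad k=-\scalar{e,\hat\zeta}/\scalar{\hat\xi,\hat\zeta}>0.
\end{equation}
By~\eqref{eq:cocycle}, $\dot a=e$ also holds along any path of the tree.

These equations have a static reading. The polar point $a(t)$ traces a string whose length is the bending, as in the duality of Hodgson and Rivin~\cite{HR}. The vector $e$ is a unit tension in the string, and~\eqref{eq:cut} balances it against a reaction directed along $\hat\xi$. Two curves with equal bending give strings $a$ and $a'$ of equal length, whence
\begin{equation}\label{eq:nostrain}
\scalar{a-a',a+a'}=0,\qquad \scalar{\dot a-\dot a',e+e'}=0.
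\end{equation}
That is, $a-a'$ is a displacement of the string $a+a'$ that causes no strain. This is the classical averaging of isometric surfaces~\cite{Pogorelov}, and it involves no linearization. The result to be proven can now be stated.

\medskip\noindent\textbf{Theorem.} \emph{Let $\Lambda$ and $\Lambda'$ be curves, $\Lambda$ not a circle. Let $h:\Lambda\to\Lambda'$ be an orientation-preserving homeomorphism that carries $\beta_+$ to $\beta'_+$ and $\beta_-$ to $\beta'_-$, as measures on pairs of endpoints. In the hyperbolic case, suppose that the graph of $h$ has zero two-dimensional Hausdorff measure, which holds whenever $\Lambda$ and $\Lambda'$ are quasicircles. Then $h$ is the restriction of an element of $G$.}
\medskip

Under these assumptions, $h$ identifies the dual trees isometrically and maps contact sets to contact sets. Primes will denote corresponding objects, e.g., $\xi'=h(\xi)$. Note that $\Lambda'$ is not a circle either, since its laminations are nonzero.

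\subsection*{The counting rule}
Suppose that $h$ has no fixed point, that $0\in\Omega_+\cap\Omega'_+$ and that $\infty\in\Omega_-\cap\Omega'_-$. Let $N_+$ be the winding number of $\xi'-\xi$ along $\Lambda$, and $N_-$ that of $1/\xi'-1/\xi$ along $\Lambda$ reversed. These count, with signs, the fixed points of an extension of $h$ to each side. Since $1/\xi'-1/\xi=(\xi-\xi')/(\xi\xi')$,
\begin{equation}\label{eq:count}
N_++N_-=2.
\end{equation}

Call an endpoint $\xi$ of a chord \emph{engaged} if $\xi\in D'$ and $\xi'\in D$. Call the chord \emph{locked} if the closed front arc of $C'$ lies in $D$ and the closed back arc of $C$ lies in $D'$, or if the same holds with primed and unprimed exchanged. Both conditions are open. On either side, the \emph{claim} is that
\begin{equation}\label{eq:claim}
\begin{aligned}
N_\pm&\geq1&&\text{if a chord has an engaged endpoint},\\
N_\pm&\geq2&&\text{if a chord is locked}.
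\end{aligned}
\end{equation}

Granting the claim, take a chord $(D,\xi_1,\xi_2)$ of $\Lambda$ on one side. Take a contact point $\eta\neq\xi_1,\xi_2$ of a support disk $E$ on the other side. Move $\Lambda'$ by $G$, and choose its lift, so that $h$ fixes $\xi_1$, $\xi_2$ and $\eta$. Then, necessarily,
\begin{equation}\label{eq:same}
C'=C.
\end{equation}

Indeed, suppose otherwise. The two circles then cross at $\xi_1$ and $\xi_2$, and $D\cap D'$ is bounded by the front arc of one and the back arc of the other. At each $\xi_i$, pick a vector $v_i$ that points into $D$ and out of $D'$. Move $\Lambda'$ by the element of $G$ that fixes $\eta$ and sends each $\xi_i$ to $\xi_i+\epsilon v_i$. Its inverse sends $\xi_i$ to $\xi_i-\epsilon v_i+O(\epsilon^2)$. For small $\epsilon>0$, both endpoints are therefore engaged and the chord is locked.

Three smaller motions follow. The first, in the stabilizer of $\eta$, makes $\partial E$ and $\partial E'$ transverse at $\eta$. The second engages $\eta$ in the manner just described. The third removes all fixed points of $h$; it exists by the discussion of area below. At this stage, $D\cap D'$ and $E\cap E'$ are nonempty, so that $0$ and $\infty$ can be placed as required (in the AdS case they already are). Claim~\eqref{eq:claim} gives $N_++N_-\geq3$, against~\eqref{eq:count}.

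By density, \eqref{eq:same} extends to all $\eta\in\Lambda\setminus\{\xi_1,\xi_2\}$. It says that $(a',e')=\pm(a,e)$ in the normalized position. In any position, then, it yields the exact relationship
\begin{equation}\label{eq:exact}
\big[\scalar{a',\hat\eta'}:\scalar{e',\hat\eta'}\big]=\big[\scalar{a,\hat\eta}:\scalar{e,\hat\eta}\big].
\end{equation}
In words, $h$ preserves the angular position of every point of the curve about every chord.

\subsection*{The virtual work lemma}
Equality of the bending angles enters claim~\eqref{eq:claim} through one lemma, which plays the part that the Hill-Mandel lemma plays in~\cite{Nassar}. Consider a pair of chords that move together: both turn by the same angle, or both are cut at the same end. The work of the tension through the displacement is
\begin{equation}\label{eq:work}
f=\scalar{a-a',e+e'}=\scalar{a,e'}-\scalar{a',e}.
\end{equation}
By~\eqref{eq:turn} and~\eqref{eq:nostrain}, $f$ is constant during a turn. By~\eqref{eq:cut}, a cut that keeps $\xi$ and $\xi'$ changes $f$ by the work of the reactions,
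\begin{equation}\label{eq:jump}
\Delta f=k'\scalar{a,\hat\xi'}-k\scalar{a',\hat\xi}.
\end{equation}
Call the pair \emph{ordered} if $\xi_1,\xi_2\in\overline{D'}$ and $\xi_1',\xi_2'\notin D$. The conclusion below is akin to Cauchy's arm lemma.

\medskip\noindent\textbf{Lemma.} \emph{Consider finitely many forward moves through ordered pairs. Suppose that the final circles are distinct and tangent at a point $p$ of both open front arcs. Then the initial circles cannot be ($i$) distinct and tangent at a point $p_0$ of both open back arcs; or ($ii$) crossing at two points of the open back arc of $C$, one of which, $p_0$, is an endpoint of the primed chord.}
\medskip

To prove it, first check that~\eqref{eq:sign} applies to the terms of~\eqref{eq:jump}. Only the AdS case is at issue. Order $\R^2$ coordinatewise and let $\varpi=(\pi,\pi)$. The rectangle spanned by a front arc is unchanged by a turn and shrinks in a cut. Hence every chord of the sequence has representatives with
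\[
\xi_2-\varpi\leq p_0\leq\xi_1<p<\xi_2.
\]
The same holds for the primed chord, with the same representatives of $p$ and $p_0$, because $p-\varpi<p_0<p$ determines the latter. Thus $\xi_1'$ lies between the points $\xi_2-\varpi$ and $\xi_2$ of $C$, and so within $\pi$ of $C$. The other three endpoints are alike. It follows that $\Delta f\leq0$ at every cut.

Next, evaluate $f$ when the circles meet. Let $n$ be the projection of $a'$ on $a^\perp$, and $n'$ that of $a$ on $a'^\perp$. Both subspaces have signature $(2,1)$, and
\[
f=\scalar{n',e'}-\scalar{n,e},\qquad \scalar{n,n}=\scalar{n',n'}\equiv\sigma^2,
\]
with $\sigma\geq0$. At the final tangency, $n$ is nonnegative on $C$, $n'$ is nonpositive on $C'$, and both vanish at $p$. So $-n$ and $n'$ are positive multiples of $\hat p$, and $f>0$. In case ($i$), the same computation gives $f<0$ initially. In case ($ii$), the arc of $C$ where $n$ is negative lies in the arc where $e$ is negative. These arcs bound nested hyperbolic half-planes, so $\scalar{n,e}\geq\sigma$. Moreover $n'$ and $e'$ are both orthogonal to the null vector $\hat p_0$, so $|\scalar{n',e'}|=\sigma$. Hence $f\leq0$ initially. Both cases are impossible since $f$ never increases, and the lemma is proven.

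The lemma also holds with primed and unprimed exchanged. The Supplemental Material derives claim~\eqref{eq:claim} from it.

\subsection*{From angles to congruence}
Suppose that a support circle $C$ has three contact points, and normalize so that $h$ fixes them. The three chords they span have vectors $e_1,e_2,e_3$ which, with $a$, form a basis of $\R^4$. The primed basis is the same. For $\eta\in\Lambda\setminus C$, scale $\hat\eta'$ so that $\scalar{a,\hat\eta'}=\scalar{a,\hat\eta}\neq0$. Then~\eqref{eq:exact} gives $\scalar{e_j,\hat\eta'}=\scalar{e_j,\hat\eta}$ for all $j$, and $\eta'=\eta$. Thus $h$ agrees with an element of $G$ on $\Lambda\setminus C$.

Suppose that both sides have such circles, $C_+$ and $C_-$. They bound disjoint disks and $\Lambda$ is not a circle, so they share at most one point. Since $\Lambda$ minus a point is connected, the proper closed subsets $\Lambda\cap C_\pm$ do not cover $\Lambda$. The two elements of $G$ then agree on an arc, hence are equal, and $h$ is their common restriction.

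Otherwise, on one side, every support circle has exactly two contact points, as on the inside of an ellipse. The lamination is then a foliation, and~\eqref{eq:exact} is integrated across its leaves to reach the same conclusion; see the Supplemental Material. This completes the proof of the theorem.

\subsection*{The role of area}
The count requires a position in which $h$ has no fixed point. The elements of $G$ that send one given point to another form a four-dimensional submanifold. Hence the set of triples $(M,\xi,h(\xi))$ with $Mh(\xi)=\xi$ is locally bi-Lipschitz to the product of the graph of $h$ with a four-dimensional cube. If the graph has zero area, this set has zero six-dimensional measure, and so does its projection to $G$. Almost every position is then free of fixed points.

In the AdS case, the graph of $h$ has four monotone coordinates and so has finite length. For quasicircles in the sphere, cut $\Lambda$ into short arcs. An arc of diameter $d$ contains a point at distance at least $d/4$ from both of its ends. By Ahlfors' three-point condition, with constant $K$, that point is at distance at least $d/(4K)$ from the other arcs. The balls of half these radii are disjoint and lie in a thin neighborhood of $\Lambda$, which has zero area. Therefore $\sum d^2\to0$ as the arcs shrink. The same holds for the image arcs in $\Lambda'$, so that the graph of any homeomorphism between quasicircles has zero area. Whether the theorem holds for all Jordan curves is not decided here.

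\subsection*{Extensions}
A bounded measured lamination $\lambda$ acts on universal Teichm\"uller space by $[u]\mapsto[E_{u_*\lambda}\circ u]$, where $E$ is the boundary map of the left earthquake. Let $[u]$ be fixed by the action of $\lambda\neq0$ followed by that of $\mu$. Then $\varphi=E_{u_*\lambda}$ is also the right earthquake along $u_*\mu$, and its graph has bending laminations $u_*\lambda/2$ and $u_*\mu/2$. A second fixed point $[u']$ gives a second graph, and the map between them that covers $u'u^{-1}$ matches the laminations. By the theorem, $u'u^{-1}$ is M\"obius, i.e., $[u']=[u]$. Merlin and Schlenker~\cite{MS} proved that a fixed point exists when $\lambda$ and $\mu$ are bounded and strongly fill. For such pairs, there is therefore exactly one.

Periodic curves are special cases. Two quasiconformal deformations of a Fuchsian group of the first kind come with an equivariant homeomorphism between their limit sets. If their bending laminations are nonzero and equal, that homeomorphism is M\"obius and the deformations are conjugate. The same holds in AdS space. For closed surfaces, this recovers the uniqueness results of~\cite{DS24,PSS} for quasi-Fuchsian manifolds and AdS spacetimes. It applies without change to surfaces with cusps or of infinite topological type. Limit sets other than Jordan curves, which~\cite{DS24,Dular} also cover, are not treated.

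\subsection*{Conclusion}
A non-round quasicircle is determined, up to isometry, by the bending laminations of its convex hull, in hyperbolic and in AdS space alike. Equal bending makes the two polar strings isometric, so that virtual work is done only by reactions of known sign. This bounds from below the number of fixed points on each side of the curve, while the two sides have only two to share. The resulting identities between angles force congruence. The argument concerns uniqueness alone; it does not say which pairs of laminations are realized by hyperbolic quasicircles.

\appendix

\subsection*{Supplemental Material: Proof of claim~\eqref{eq:claim} for finitely many creases}
A \emph{finite model} consists of a triangulated polygon and the following data. Each vertex has two points $\xi\neq\xi'$. Each triangle has two disks $D$ and $D'$, whose boundaries pass through the points of its vertices in positive order. Crossing an interior edge turns both disks about that edge by the same angle $\theta\geq0$. All disks, including those met during turns, are bounded in $\C$. On each boundary edge, the two outer arcs are joined by a \emph{matching}, i.e., an increasing homeomorphism without fixed points. The two resulting closed paths need not be simple. Let $N$ be the winding number of $\xi'-\xi$ along them.

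A small motion of the primed data preserves $N$ and the hypotheses of the claim, so general position may be assumed. Call an \emph{incidence} a tangency of $C$ and $C'$, or the presence of one of the four endpoints on the other circle. For a fixed angle, each incidence is an analytic hypersurface in $G$. Two simultaneous incidences, a tangency that is stationary in the angle, and $C=C'$ all have codimension at least two. Thus each turn may be assumed to meet finitely many incidences, one at a time, and none at its ends.

Let $c$ be a pair of chords without incidence, with front arcs $\gamma$ and $\gamma'$. A matching is an increasing path across the square $\gamma\times\gamma'$, and its \emph{winding} is the variation of $\arg(\xi'-\xi)/2\pi$. Let $w(c)$ be the least winding of a matching. The map $\xi'-\xi$ has at most two zeros in the square, namely the crossings of the arcs. Its Jacobian there is $-\det(\dot\gamma,\dot\gamma')$. This is negative where $\gamma$ leaves $D'$ and $\gamma'$ enters $D$, and positive where $\gamma$ enters $D'$ and $\gamma'$ leaves $D$.

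Say that a matching passes a crossing \emph{cheaply} if the point that leaves the other disk there arrives first, and \emph{dearly} otherwise. By the sign of the Jacobian,
\begin{equation}\label{eq:dear}
\text{winding}=\text{constant}+\#\{\text{dear passages}\}.
\end{equation}
A single crossing can be passed cheaply. So can two crossings that occur in the same order on both arcs.

Now let $c$ sit on an oriented edge of the model, at any stage of its turn. Let $W(c)$ be the winding of $\xi'-\xi$ along the part of the boundary ahead of $c$. Call $c$ \emph{loaded} if, possibly after exchanging primed and unprimed,
\begin{itemize}
\item forward moves lead from $c$, through ordered pairs, to a tangency on both open front arcs; and
\item either $\overline D\subset D'$, or both crossings lie on the open back arc of $C$ and the open front arc of $C'$.
\end{itemize}
The square of a loaded pair contains no crossing. The main step is the inequality
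\begin{equation}\label{eq:induction}
W(c)\geq\begin{cases}w(c)-1&\text{if $c$ is loaded},\\ w(c)&\text{otherwise}.\end{cases}
\end{equation}
It holds on boundary edges by definition of $w$. Proceed backward from there, through turns and triangles.

\begin{enumerate}
\item \emph{Changes of $w$ in a backward turn.} Here $W$ is constant, and $w$ changes only when a crossing appears in the square or disappears from it.

Suppose that an endpoint meets the other front arc. That arc is retreating, so the endpoint is leaving the other disk. Take $\xi_1$; the other endpoints are symmetric. In a fixed matching, $\xi$ arrives first at any crossing close enough to $\xi_1$. If such a crossing disappears, then $\xi_1$ was in $D'$, the arc $\gamma$ left $D'$ there, and the passage was cheap. A matching that passes the remaining crossing, if any, cheaply is then optimal before and after, and $w$ is unchanged. If the crossing appears, then $\gamma$ enters $D'$ there and the old optimal matching passes it dearly. So $w$ does not increase, and it drops by one if the square has no other crossing.

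Suppose that the front arcs are externally tangent. The two nearby crossings occur in opposite orders on the two arcs, each arc entering before it leaves. They cannot both be passed cheaply, and a matching that avoids their vicinity passes exactly one cheaply. So $w$ is unchanged.

Suppose that the front arcs are internally tangent. The two nearby crossings occur in the same order, so $w$ is lower by one when they exist. Thus $w$ increases only when two such crossings disappear. It then increases by one, the disks become nested, and the pair passes from unloaded to loaded. This is consistent with~\eqref{eq:induction}.

\item \emph{Unloading in a backward turn.} It must be checked that $w$ drops whenever a pair ceases to be loaded.

If $\overline D\subset D'$, the next incidence is a tangency. On both front arcs, it lowers $w$ by one. On both back arcs, it contradicts case ($i$) of the lemma. On the back arc of $C$ and the front arc of $C'$, it leaves the pair loaded. On the front arc of $C$ and the back arc of $C'$, it cannot occur: at slightly larger angles, the point of tangency would lie in $D\setminus D'$.

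If the circles cross, their crossings may merge, which leaves the pair loaded, or one may reach an endpoint. Reaching $\xi_i'$ contradicts case ($ii$) of the lemma. Upon reaching $\xi_i$, the crossing appears in the square as its only one, and $w$ drops by one.

\item \emph{Triangles.} Let $c=(\xi_1,\xi_3)$ be cut at $\xi_2$ into $c_1=(\xi_1,\xi_2)$ and $c_2=(\xi_2,\xi_3)$. Concatenation gives
\begin{align*}
W(c)&=W(c_1)+W(c_2),\\
w(c)&\leq w(c_1)+w(c_2).
\end{align*}
This suffices if neither $c_i$ is loaded. They cannot both be loaded. Indeed, sharing $\xi_2$, they would be ordered in the same sense. Follow the moves of $c_1$ in reverse with the chords reversed, cut from $(\xi_2,\xi_1)$ to $c_2$, and follow the moves of $c_2$. These are forward moves, and they contradict case ($i$) of the lemma.

Suppose then that only $c_1$ is loaded, the other case being symmetric. If $\overline D\subset D'$, then $c$ is loaded and~\eqref{eq:induction} holds. Otherwise, going from $\xi_2$ to $\xi_1$, the circle $C$ leaves $D'$ at a point $p$ and reenters it at a point $q$. These points occur in the same order on $C'$, between $\xi_1'$ and $\xi_2'$. If $\xi_3$ precedes $p$, then $c$ is again loaded. If not, $p$ lies in the square of $c$. A concatenated matching reaches $p$ with $\xi'$ first, that is, dearly. Some other matching passes all crossings cheaply, so $w(c)\leq w(c_1)+w(c_2)-1$. This proves~\eqref{eq:induction}.
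\end{enumerate}

To conclude, let $c$ have an engaged endpoint, which may be taken to be $\xi_1$, and let $\bar c$ be its reverse. Neither is ordered in either sense, so neither is loaded, and
\[
N=W(c)+W(\bar c)\geq w(c)+w(\bar c).
\]
The right side is the winding of a matching of the whole circles that respects both endpoints. Cut the circles open at $\xi_1$ and $\xi_1'$. The resulting square contains two crossings. Along its boundary, let $\xi$ go around first and $\xi'$ second. The winding is $2$, because $\xi_1'\in D$ and $\xi_1\in D'$, and exactly one passage is dear. By~\eqref{eq:dear}, every matching has winding at least $1$. If $c$ is locked, both crossings lie on the front arc of one circle and on the back arc of the other. The same point then arrives first at both, exactly one passage is dear, and the winding is $2$. This is the claim for finite models.

\subsection*{Supplemental Material: Proof of claim~\eqref{eq:claim} in general}
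Let $u=F'^{-1}hF$. It suffices to approximate $F$ and $F'u$ uniformly by the boundary paths of a finite model that contains the given pair of chords. Indeed, $|h(\xi)-\xi|$ has a positive minimum, so a close enough model has $N=N_+$.

First, observe that a support disk with contact points at the ends of a short arc $I\subset\Lambda$ has a small front arc over $I$. In the AdS case, that front arc lies in the rectangle spanned by $I$. In the hyperbolic case, the segment joining the ends of $I$ is a crosscut of the bounded domain $\Omega_+$. The front arc lies in the closed region bounded by $I$ and this segment, hence in the Euclidean convex hull of $I$.

Next, choose finitely many contact points that cut $\Lambda$ into short arcs, and a support disk at each. Let $T$ be the finite subtree spanned by these disks and by the given one, which serves as its root. For $x\in\partial\Hy^2$, follow the leaves that separate the root from $x$, and let $t(x)$ be the last point of $T$ so reached. Either $F(x)$ is a contact point of $D_{t(x)}$, and $B(t(x))x=F(x)$, or it lies between two consecutive contact points. In the second case, the open arc between them contains none of the chosen points, for otherwise $T$ would continue in that direction. By the observation, $B(t(x))x$ is uniformly close to $F(x)$. Likewise, $B'(t(x))u(x)$ is uniformly close to $F'u(x)$.

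Finally, divide the edges of $T$ into short intervals. On each, replace $\ell(t)$ in~\eqref{eq:cocycle} by one leaf crossed in that interval, and keep the value of $B$ at the root. Use the same intervals and the corresponding leaves for $B'$. Along an edge, the leaves meet a compact set and their endpoints are monotone. So $J_{\ell(t)}$ is bounded with countably many discontinuities, and the step functions converge to it in $L^1$. By Gr\"onwall's inequality, the modified cocycles $B_n$ and $B_n'$ converge to $B$ and $B'$ uniformly on $T$.

Weight each selected leaf by the total length of its intervals. Complete these leaves and the given chord into a triangulated ideal polygon, giving weight zero to the added edges. The cocycles $B_n$ and $B_n'$ define a finite model on it, with exactly equal angles, that contains the given pair. Its disks are close to support disks and are therefore bounded. Its boundary paths are $B_n(t_n(x))x$ and $B_n'(t_n(x))u(x)$, where $t_n(x)$ is an end of an interval that contains $t(x)$. They provide the desired approximation.

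\subsection*{Supplemental Material: Proof of congruence for foliations}
Suppose that, on one side, every support circle has exactly two contact points. Take a path of the tree that crosses more than one leaf. The leaf depends continuously on the parameter $s$, so $a_s$ and $a_s'$ are of class $C^1$. The plane
\[
\Pi_s=\operatorname{span}(a_s,e_s)=\{\hat\xi_1(s),\hat\xi_2(s)\}^\perp
\]
is continuous and nonconstant. The set $Z$ of interior parameters at which it is not locally constant is thus nonempty and has no isolated point. Let $V(s)$ be the span of the polar vectors in a small enough neighborhood of $s$. It has dimension at least three on $Z$. Choose $t\in Z$ where this dimension is least, and let $V=V(t)$.

Since $\dot a=e$, relationship~\eqref{eq:exact} equates the logarithmic derivatives of $\scalar{a_s,\hat\eta}$ and $\scalar{a_s',\hat\eta'}$. For $\eta\neq\xi_1(t),\xi_2(t)$, the vector $\hat\eta'$ can then be scaled so that
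\begin{equation}\label{eq:integrated}
\scalar{a_s',\hat\eta'}=\scalar{a_s,\hat\eta}
\end{equation}
along any path from $t$, for as long as $\eta$ is not a contact point. The vectors $\hat\eta$ span $\R^4$, and so do the $\hat\eta'$. Hence there is an injective linear map $L:V\to\R^4$ with $La_s=a_s'$ near $t$ and
\begin{equation}\label{eq:L}
\scalar{Lv,\hat\eta'}=\scalar{v,\hat\eta}\qquad(v\in V).
\end{equation}
The quadratic form $Q(v)=\scalar{Lv,Lv}-\scalar{v,v}$ vanishes on $\Pi_s$ for $s$ near $t$.

\begin{enumerate}
\item \emph{The form $Q$ is zero.} If $\dim V=3$, this is because a nonzero form vanishes on at most two planes. Let $\dim V=4$ and let $s\in Z$ be near $t$, so that $\dim V(s)=4$. Suppose that $a_s\notin\ker Q$. The projective quadric $Q=0$ is then smooth at $a_s$. Locally, it is a plane, or it carries one or two rulings which comprise all of its lines. A $C^1$ path whose tangent lines lie in the quadric stays in that plane or on one line. This gives $\dim V(s)\leq3$, a contradiction. So $a_s\in\ker Q$ for all such $s$, and $e_s\in\ker Q$ as well since $Z$ has no isolated point. As $\Pi_s$ is locally constant off $Z$, all planes $\Pi_s$ near $t$ lie in $\ker Q$, and $Q=0$.

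\item \emph{Reduction to a reflection.} By Witt's theorem, $L$ extends to an isometry of $\R^4$. Apply its inverse to the primed data, working projectively from here on. Equation~\eqref{eq:L} becomes $\hat\eta'-\hat\eta\in V^\perp$. If $V=\R^4$, then $h$ is the identity. Otherwise $V^\perp=\R b$ for some $b\in\Pi_t^\perp$. If $b$ is null, it lies above an endpoint $\xi_i(t)$, so $\scalar{b,\hat\eta}\neq0$. Then $\hat\eta$ is the only null vector in $\hat\eta+\R b$, and $h$ is again the identity. If $b$ is not null, then
\[
h(\eta)\in\{\eta,\rho\eta\}\quad\text{for all }\eta\in\Lambda,
\]
where $\rho$ is the reflection in $V$. This reflection exchanges the endpoints of every leaf with $\Pi_s\perp b$. Composing with $\rho$ if needed, assume that $h$ fixes both endpoints at $t$.

\item \emph{No point is reflected.} Suppose that $h(\eta)=\rho\eta\neq\eta$ for some $\eta$. Along any path of the tree from $t$, let $I$ be the maximal initial interval on which $h$ fixes both endpoints. It is closed. On $I$, the vectors $a_s$ and $a_s'$ rotate at unit rate about the same lines from the same initial value, so they are equal. Moreover, $\eta$ is never a contact point on $I$, since it is not fixed. Equation~\eqref{eq:integrated} then gives $a_s\perp b$, hence $\Pi_s\perp b$, throughout $I$. At the end of $I$, the reflection $\rho$ thus exchanges two points that $h$ fixes. By continuity, $h$ is the identity near both, so $I$ is the whole path. Therefore $h$ fixes all contact points. These are dense, which contradicts the choice of $\eta$.
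\end{enumerate}

Thus $h$ is the restriction of an isometry. That isometry preserves the orientation of the curve and maps the support circles of the chosen side to those of the same side. It therefore belongs to $G$, as was to be proven.

\end{document}
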